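\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
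\DeclareMathOperator{\Ann}{Ann}
\let\geq\geqslant
\let\leq\leqslant

\title[Embedding smooth affine varieties]
{On embeddings of smooth affine varieties in affine spaces of twice the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth affine variety $X$ of dimension $n\geq 3$, over an algebraically closed field of characteristic different from $2$, has a closed embedding in $\A^{2n}$ if and only if its Segre class $s_n(X)\in \CH_0(X)$ vanishes. So the obstruction of Bloch, Murthy and Szpiro is the only one. In particular, Whitney's strong embedding theorem holds in these dimensions for all varieties over $\overline\F_p$, $p$ odd, and for all uniruled varieties. We also show that, for $2N>3n$, there is a finite immersion of $X$ in $\A^N$ if and only if the module of $1$-forms of $X$ is generated by $N$ elements.
\end{abstract}

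\maketitle

\section{Introduction}

This article concerns the algebraic counterpart of Whitney's theorem that every smooth $n$-manifold embeds in $\mathbb R^{2n}$ \cite{Wh44}. We determine which smooth affine varieties of dimension $n\geq3$ are isomorphic to closed subvarieties of $\A^{2n}$. On the way, we prove an algebraic version of the Hirsch--Smale existence theorem for immersions. The ground field $k$ is algebraically closed, of characteristic different from $2$.

Every smooth affine variety $X$ of dimension $n$ has a closed embedding in $\A^{2n+1}$, by general projection; see Swan \cite{Sw74}, Holme \cite{Ho75}, Kaliman \cite{Ka91} and Srinivas \cite{Sr91}. More recent theorems allow other targets, again of dimension at least $2n+1$ \cite{FS20, Ka22}. Bloch, Murthy and Szpiro \cite{BMS89} found that $2n+1$ cannot be lowered in general. Write $s(X)=c(T_X)^{-1}$ for the total Segre class in the Chow ring, and $s_n(X)\in\CH_0(X)$ for its part of codimension $n$. This class is zero when $X$ embeds in $\A^{2n}$, and they gave complex examples in every dimension for which it is not zero.

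The problem we address is whether the vanishing of $s_n(X)$ is also sufficient. As far as we know this has remained open, and $2n+1$ has been the best general bound even over $\overline\F_p$, where the obstruction is always zero for $n\geq2$.

By an \emph{immersion} we mean an unramified morphism, and $\Omega_X$ denotes the module of regular $1$-forms. Our results are as follows.

\begin{theorem}\label{EMB}
For a smooth affine variety $X$ of dimension $n\geq 3$, the following are equivalent:
\begin{enumerate}
\item $s_n(X)=0$ in $\CH_0(X)$;
\item $\Omega_X$ is generated by $2n-1$ elements;
\item there is a finite immersion $X\to\A^{2n-1}$;
\item there is a closed embedding $X\to\A^{2n}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The implication $(4)\Rightarrow(1)$ is the obstruction of \cite{BMS89}, and $(1)\Rightarrow(2)$ is a consequence of Murthy's splitting theorem \cite{Mu94}. What is new is $(2)\Rightarrow(3)\Rightarrow(4)$. We do not know whether $(1)$ implies $(4)$ for surfaces.
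\end{remark}

The implication $(2)\Rightarrow(3)$ is a special case of the next statement.

\begin{theorem}\label{IMM}
Let $X$ be a smooth affine variety of dimension $n\geq1$, and let $2N>3n$. There is a finite immersion $X\to\A^N$ if and only if $\Omega_X$ is generated by $N$ elements.
\end{theorem}

For instance, if $T_X$ is trivial, then $X$ has a finite immersion in $\A^{\lfloor 3n/2\rfloor+1}$.

\begin{corollary}\label{COR}
A smooth affine variety $X$ of dimension $n\geq3$ has a closed embedding in $\A^{2n}$ in each of the following cases:
\begin{enumerate}
\item[(a)] $k=\overline\F_p$, with $p$ odd;
\item[(b)] $X$ is uniruled;
\item[(c)] $T_X$ is stably trivial.
\end{enumerate}
\end{corollary}

Our model is a theorem of Di Scala, Kasuya and Zuddas \cite{DKZ16}. They prove that a closed almost complex manifold of complex dimension $n$ embeds pseudo-holomorphically in $\mathbb R^{4n}$, with some almost complex structure, exactly when its top Segre number is zero. Their idea is to solve the problem first for complex vector bundles, to pass to an actual immersion by the Hirsch--Smale theorem, and to cancel the double points, whose algebraic number is $-\frac12$ times the Segre number. We follow this plan. Since the structure of $\A^{2n}$ cannot be adapted to the map, the differential topological steps need algebraic replacements. Theorem~\ref{IMM} replaces the Hirsch--Smale theorem. The Whitney trick is replaced by the cancellation of vector bundles on a surface of double points, and the division by $2$ is made possible by the absence of torsion among zero-cycles on that surface.

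We also use the method of removal of singularities of Gromov and Eliashberg, in which the components of a formal solution are made genuine one at a time. They developed it for smooth manifolds and for Stein manifolds \cite{GE71}, \cite[Section 2.1]{Gr86}. The main additional difficulty for affine varieties is to obtain a finite morphism.

Section~\ref{prelim/sec} collects the results that we quote, together with two elementary lemmas. Theorem~\ref{IMM} is proved in Section~\ref{imm/sec}. In Section~\ref{double/sec} we study the double points of a map to $\A^{2n-2}$, and in Section~\ref{emb/sec} we remove them, proving Theorem~\ref{EMB} and Corollary~\ref{COR}. Section~\ref{final/sec} contains some comments on the hypotheses.

\section{Preliminaries}\label{prelim/sec}

From now on, $X=\Spec A$ is a smooth connected affine variety of dimension $n$ over $k$, and $\Omega=\Omega_X$. Points are closed points. We identify a tuple $f=(f_1,\dots,f_r)$ of elements of $A$ with a morphism $X\to\A^r$. It is an immersion when $df_1,\dots,df_r$ generate $\Omega$. A set of negative dimension is empty, and \emph{general} refers to a dense open subset of a finite dimensional parameter space.

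We will need three theorems on projective modules.

\begin{theorem}[Murthy \cite{Mu94}]\label{murthy}
A projective $A$-module $P$ of rank $n$ has a free summand of rank one if and only if $c_n(P)=0$ in $\CH_0(X)$.
\end{theorem}

\begin{theorem}[Suslin \cite{Su77}; Murthy--Swan \cite{MS76} for $d=2$]\label{suslin}
Over a finitely generated $k$-algebra of dimension $d$, stably isomorphic projective modules of rank at least $d$ are isomorphic.
\end{theorem}

The third theorem goes back to Ro\u{\i}tman \cite{Ro80} in the smooth case.

\begin{theorem}[Krishna \cite{Kr19}]\label{roitman}
Let $R$ be a reduced finitely generated $k$-algebra of pure dimension $d\geq2$. The subgroup $F^dK_0(R)$ of $K_0(R)$ generated by the classes of smooth points is torsion-free. If $R$ is smooth, then $\CH_0(\Spec R)$ is torsion-free.
\end{theorem}

For $\ell=2,3$, let $\cH_\ell$ be the Hilbert scheme of subschemes of $X$ of length $\ell$. It has dimension $\ell n$. A finite scheme is \emph{curvilinear} if its tangent spaces have dimension at most one; it then has only finitely many subschemes. The members of $\cH_2$ and $\cH_3$ that are supported at a single point form three families:
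\begin{itemize}
\item the tangent directions $\cT\subset\cH_2$, with $\dim\cT=2n-1$;
\item the curvilinear ones $\cC\subset\cH_3$, with $\dim\cC=3n-2$;
\item the non-curvilinear ones $\cN\subset\cH_3$, which correspond to tangent $2$-planes, with $\dim\cN\leq3n-4$.
\end{itemize}
For $\cZ\subset\cH_\ell$ and a tuple $f$, we denote by $\cZ(f)$ the set of all $\zeta\in\cZ$ on which $f$ is constant, that is, which lie in a scheme-theoretic fiber of $f$.

A morphism embeds a finite subscheme $\zeta$ if and only if it is non-constant on every subscheme of $\zeta$ of length $2$. In particular, an immersion embeds every member of $\cT$, $\cC$ and $\cN$. A finite morphism $f$ is a closed embedding if and only if $\cH_2(f)=\emptyset$.

\begin{lemma}\label{general}
Let $f=(f_1,\dots,f_r)$ and $w=(w_1,\dots,w_c)$ be tuples in $A$. Put $f_P=f+P(w)$, where $P$ is a general $r$-tuple of polynomials of degree at most $2$ in $c$ variables.
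\begin{enumerate}
\item[(a)] If $\cZ\subset\cH_\ell$ is a given constructible set, $\ell\in\{2,3\}$, and $(f,w)$ embeds every member of $\cZ$, then $\dim\cZ(f_P)\leq\dim\cZ-r(\ell-1)$.
\item[(b)] If $(f,w)$ is finite and $r\geq n$, then $f_P$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\zeta\in\cZ$, and suppose that $f_P$ is constant on $\zeta$ for some $P$. Then $w$ embeds $\zeta$, so the polynomials in $w$ of degree at most $2$ span $\cO(\zeta)$. Hence, the tuples $P$ for which $f_P$ is constant on $\zeta$ form an affine subspace of codimension $r(\ell-1)$. The claim follows by projecting the set of all such pairs $(\zeta,P)$ to the space of tuples $P$.

(b) Up to a translation, $f_P$ is the composition of the finite morphism $(f,w,(w_iw_j)_{i\leq j})$ with a linear projection to $\A^r$, whose center is a general linear subspace of codimension $r$ in the hyperplane at infinity. The closure of the image of $X$ meets this hyperplane in dimension at most $n-1<r$. So it misses the center, and the projection is finite on it.
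\end{proof}

The second lemma is a form of Nagata's trick for Noether normalization.

\begin{lemma}\label{nagata}
Let $C\subset C'$ be rings, let $h\in C'$, and let $v\in C'$ be integral over $C[h]$. Let $Q\in C[T]$ be monic of positive degree. For all large $m$, the element $h$ is integral over $C[v+Q(h)^m]$.
\end{lemma}

\begin{proof}
Write $v^e+\sum_{i=1}^e c_i(h)v^{e-i}=0$ with $c_i\in C[T]$, and substitute $v=z-Q(h)^m$, where $z=v+Q(h)^m$. If $m>\deg c_i$ for all $i$, this is an equation for $h$ over $C[z]$ with leading coefficient $\pm1$.
\end{proof}

\section{The proof of Theorem~\ref{IMM}}\label{imm/sec}

A member of $\cC$ is given by a surjection $\gamma\colon A\to k[t]/(t^3)$. This induces a surjection $\gamma\colon\Omega\to (k[t]/(t^2))\,dt$, and we say that a form \emph{vanishes} on the subscheme if it lies in the kernel. For a tuple of forms $\omega$, let $\cC(\omega)$ be the set of members of $\cC$ on which all of them vanish. Since $2\neq0$ in $k$, we have $\cC(df)=\cC(f)$.

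The following proposition allows us to exchange a form for an exact one.

\begin{proposition}\label{key}
Let $\omega=(\omega_1,\dots,\omega_r)$ be forms such that $\cL=\Omega/(\omega_1,\dots,\omega_r)$ is locally cyclic. Put $J=\Ann\cL$, and let $\delta\colon A\to\cL$ be the derivation induced by $d$.
\begin{enumerate}
\item[(a)] The map $\delta|_J$ is $A$-linear, and $\delta(J)=\fb\cL$ for an ideal $\fb\supset J$. Every point of $V(\fb)$ is the support of a member of $\cC(\omega)$.
\item[(b)] Suppose that $\cL$ is cyclic and $\cC(\omega)=\emptyset$. Then $A=k[y,w_1,\dots,w_c]$ for some elements $y,w_i$ such that $\omega_1,\dots,\omega_r,d(y+P(w))$ generate $\Omega$ for every polynomial $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) For $a\in A$ and $y\in J$ we have $\delta(ay)=a\,\delta y+y\,\delta a=a\,\delta y$. As $\cL$ is an invertible $A/J$-module, the submodule $\delta(J)$ has the stated form.

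Let $x\in V(\fb)$, and identify $\cL_x$ with $A_x/J_x$. Since $\Omega_x$ is free, the surjection $\Omega_x\to A_x/J_x$ lifts to a derivation $\partial$ of $A_x$, which is non-zero at $x$. We have $\omega_i(\partial)\in J_x$. Moreover, $\partial$ maps $J_x$ into the maximal ideal, because $x\in V(\fb)$. The formula
$$\gamma(f)=f(x)+t\,(\partial f)(x)+\tfrac12t^2\,(\partial^2f)(x)$$
defines a surjective homomorphism $A\to k[t]/(t^3)$. For every form $\alpha$,
$$\gamma(\alpha)=\big(\alpha(\partial)(x)+t\,\partial(\alpha(\partial))(x)\big)\,dt,$$
as one checks on $\alpha=a\,df$. Therefore $\gamma(\omega_i)=0$ for all $i$.

(b) Let $\theta$ generate $\cL$. By (a) we have $\fb=A$, so there is $y\in J$ with $\delta y=\theta$. Let $B$ be the subalgebra $\ker\delta$. We claim that $A=B+By$. Given $f\in A$, write $\delta f=a\theta$ and $\delta a=a'\theta$. Then $b=a-a'y$ lies in $B$, and $\delta(f-by)=(a-b)\theta=0$, which proves the claim. Hence $A=k[y,w_1,\dots,w_c]$ with all $w_i\in B$, and $\delta(y+P(w))=\theta$ for every $P$.
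\end{proof}

\begin{proof}[Proof of Theorem~\ref{IMM}]
The `only if' part is clear. Suppose that $\Omega$ is generated by $N$ elements. We first construct an immersion, and then we make it finite.

\medskip
\emph{Step 1: an immersion.} We show by induction on $i=0,\dots,N$ that $\Omega$ has generators
$$dF_1,\dots,dF_i,\theta_{i+1},\dots,\theta_N\qquad\text{with}\qquad\dim\cC(F_1,\dots,F_i)\leq3n-2-2i.$$
The case $i=0$ is the hypothesis. Suppose that this holds for some $i<N$. Let $V\subset A$ be a finite dimensional subspace that contains $1$ and generates the algebra $A$. For $l\geq i+2$, put $\theta'_l=\theta_l+a_l\theta_{i+1}$ with $a_l\in V$.

If all the $\theta'_l$ vanish on some $\zeta\in\cC(F_1,\dots,F_i)$, then the image of $\theta_{i+1}$ generates $(k[t]/(t^2))\,dt$. As $V$ surjects onto $k[t]/(t^2)$, the vanishing on $\zeta$ imposes $2(N-i-1)$ independent affine conditions on $(a_l)$. So, for general $(a_l)$, the tuple $\omega=(dF_1,\dots,dF_i,\theta'_{i+2},\dots,\theta'_N)$ satisfies
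$$\dim\cC(\omega)\leq3n-2-2i-2(N-i-1)=3n-2N<0.$$
The module $\Omega/(\omega)$ is generated by $\theta_{i+1}$. Take $y$ and $w$ as in Proposition~\ref{key}(b), and put $F_{i+1}=y+P(w)$ with $P$ general of degree at most $2$. Then $\omega$ and $dF_{i+1}$ generate $\Omega$. The bound on $\dim\cC(F_1,\dots,F_{i+1})$ follows from Lemma~\ref{general}(a) with $r=1$. For $i=N$ we obtain an immersion $X\to\A^N$.

\medskip
\emph{Step 2: finiteness.} Choose an immersion $F\colon X\to\A^N$ and a tuple $h=(h_1,\dots,h_d)$ such that $(F,h)$ is finite, with $d$ as small as possible. We suppose that $d\geq1$ and reach a contradiction.

Write $F=(G,v,u)$, where $G$ has $N-2$ components. Add general polynomials of degree at most $2$ in $(v,u)$ to the components of $G$ and of $h$. The map $(G,v,u)$ is still an immersion. Since $N-2+d\geq n$, Lemma~\ref{general} shows that now
$$(G,h)\text{ is finite},\qquad\dim\cN(G)\leq3n-2N<0,\qquad\dim\cC(G)\leq3n+2-2N\leq1.$$
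By the second property, the kernel of $dG$ has dimension at most one at every point, so $\cL=\Omega/(dG)$ is locally cyclic. Let $J$, $\delta$ and $\fb$ be as in Proposition~\ref{key}(a). By the third property, $\dim V(\fb)\leq1$.

For $c\in k$, let $\Sigma_c$ be the support of $\cL/(\delta v+c\,\delta u)$. This is the closed set where $(G,v+cu)$ fails to be an immersion. The sets $\Sigma_c$ are pairwise disjoint, because $\delta u$ and $\delta v$ generate $\cL$. So we can choose $c$ such that $\Sigma=\Sigma_c$ contains no irreducible component of $V(\fb)$. Then $\Sigma\cap V(\fb)$ is finite. Replace $v$ by $v+cu$, and let $\fa\supset J$ be the ideal of $\Sigma$.

We first modify $v$, keeping $\Sigma$ fixed. The algebra $A/(\fa+\fb^2)$ is finite dimensional, so there is a monic $Q\in k[T]$ of positive degree with $Q(h_1)\in\fa+\fb^2$. Given $m\geq1$, choose $f\in\fb^2$ with $f\equiv Q(h_1)^m$ modulo $\fa$. We have $\delta f\in\fb\cL=\delta(J)$, so $\delta f=\delta y$ for some $y\in J$. Then $v'=v+f-y$ satisfies
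$$\delta v'=\delta v,\qquad v'\equiv v+Q(h_1)^m\pmod{\fa}.$$
Thus $(G,v',u)$ is an immersion, and $(G,v')$ is an immersion outside $\Sigma$. Put
$$C=k[G,v',h_2,\dots,h_d]\subset A.$$
Since $v$ is integral over $k[G,h]$, we can apply Lemma~\ref{nagata} in $A/\fa$. For large $m$, it gives a monic $Q'\in C[T]$ of positive degree with $Q'(h_1)\in\fa$.

Next, put $u'=u+Q'(h_1)^{m'}$ with $m'\geq2$. At the points of $\Sigma$ we have $du'=du$, hence $(G,v',u')$ is an immersion. The element $u$ is integral over $k[G,h]\subset C[h_1]$. By Lemma~\ref{nagata}, $h_1$ is integral over $C[u']$ for large $m'$. As $A$ is finite over $k[G,h]$, it is then finite over $C[u']$. This means that $(G,v',u',h_2,\dots,h_d)$ is finite, against the minimality of $d$.
\end{proof}

\section{The surface of double points}\label{double/sec}

In this section and in the next one we assume that $n\geq3$. We begin by putting a finite immersion in general position.

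\begin{proposition}\label{position}
Suppose that $X$ has a finite immersion in $\A^{2n-1}$. Then there are a finite morphism $g\colon X\to\A^{2n-2}$ and an element $u\in A$ such that $(g,u)$ is an immersion and
$$\dim\cT(g)\leq1,\qquad\dim\cH_2(g)\leq2,\qquad\dim\cH_3(g)\leq1.$$
\end{proposition}

\begin{proof}
Choose a finite immersion $F=(F',u)\colon X\to\A^{2n-2}\times\A^1$ for which $e=\dim\cH_2(F)$ is minimal. Put $g=F'+P(u)$, with $P$ general as in Lemma~\ref{general}. Then $(g,u)$ is an immersion, and $g$ is finite because $2n-2\geq n$. Lemma~\ref{general}(a) gives
$$\dim\cT(g)\leq1,\qquad\dim\cC(g)\leq2-n<0,\qquad\dim\big(\cH_2(g)-\cH_2(F)\big)\leq2.$$
It also shows that the members of $\cH_3(g)$ which are embedded by $F$ form a set of dimension at most $3n-2(2n-2)=4-n\leq1$.

We claim that $e\leq1$. The module $\Omega/(dg)$ is generated by $du$, and $\cC(g)=\emptyset$. By Proposition~\ref{key}(b) and Lemma~\ref{general}(a), there is $u'\in A$ such that $(g,u')$ is an immersion and
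$$\dim\cH_2(g,u')\leq\dim\cH_2(g)-1\leq\max(e,2)-1.$$
This immersion is finite, so the claim follows from the minimality of $e$. In particular $\dim\cH_2(g)\leq2$.

Finally, a member of $\cH_3(g)$ that is not embedded by $F$ contains some $\xi\in\cH_2(F)$. The fibers of $g$ are finite, and they are curvilinear since $(g,u)$ is an immersion. So each $\xi$ lies in only finitely many members of $\cH_3(g)$, and we get $\dim\cH_3(g)\leq1$.
\end{proof}

Let $\tau$ be the involution of $X\times X$ that exchanges the factors. Write $A\otimes A=R\oplus M$, where $R$ is the subring of symmetric elements and $M$ is the $R$-module of skew-symmetric elements. The points of $\Spec R$ are the unordered pairs $\{x,y\}$. The ideal $I$ of the diagonal contains $M$, and is generated by the elements
$$\Delta f=f\otimes1-1\otimes f\in M,\qquad f\in A.$$

Let $\widetilde X=\PP(I)$ be the blow-up of $X\times X$ along the diagonal, $E$ the exceptional divisor, and $p\colon\widetilde X\to X$ the first projection. The involution $\tau$ lifts to $\widetilde X$. A point of $\widetilde X$ is a pair $(x,\xi)$ with $x\in\xi\in\cH_2$, and $E$ is identified with $\cT$. Every element of $I$ defines a section of the line bundle $L=\cO(-E)$, and the section $\Delta f$ vanishes at $(x,\xi)$ exactly when $f$ is constant on $\xi$.

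So we look for $2n$ sections of $L$ of the form $\Delta f$ with no common zero. The next proposition solves this problem formally, allowing two of the sections to be arbitrary elements of $M$.

\begin{proposition}\label{formal}
Let $g$ be as in Proposition~\ref{position}. There are $s_1,s_2\in M$ such that the sections $\Delta g_1,\dots,\Delta g_{2n-2},s_1,s_2$ of $L$ have no common zero on $\widetilde X$.
\end{proposition}

\begin{proof}
It is enough to generate the $R$-module $\cM=M/(\Delta g_1,\dots,\Delta g_{2n-2})$ by two elements, since $M$ generates $I$.

We first check that $\cM$ is locally cyclic. Let $\fm\subset R$ be the ideal of a pair $\{x,y\}$. If $x\neq y$, choose $f$ with $f(x)\neq f(y)$. Then $(\Delta f)^2$ is a unit of $R_\fm$, and $\Delta f$ generates $M_\fm$. If $x=y$, then $\fn=\fm\oplus M$ is the ideal of the point $(x,x)$. The skew-symmetric part of $\fn I$ is $\fm M$, and $\tau$ acts on $I/\fn I=T^*_xX$ by $-1$. Hence $M/\fm M\cong T_x^*X$, with $\Delta f$ corresponding to $df$. It follows that $\Delta u$ generates $\cM_\fm$ in this case.

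Put $R_0=R/\sqrt{\Ann\cM}$ and $\Lambda=\cM\otimes_RR_0$, which is an invertible $R_0$-module. By Nakayama's lemma, we only have to generate $\Lambda$ by two elements, and we may assume that $R_0\neq0$. By the above description, $\Spec R_0$ is the image of the common zero set of the $\Delta g_i$ in $\widetilde X$, under a map with finite fibers on this set. The zero set is defined by $2n-2$ equations, and $\dim\cH_2(g)\leq2$. So $R_0$ has pure dimension $2$.

For $m,m'\in M$ we have $(m\,\Delta g_i)\,m'=(mm')\,\Delta g_i$, so $m\,\Delta g_i\in\Ann\cM$. Therefore, multiplication induces a map $\mu\colon\Lambda\otimes\Lambda\to R_0$, that is, a section of $\Lambda^{-2}$. It does not vanish at the pairs with $x\neq y$, whereas the section $\Delta u$ of $\Lambda$ does not vanish at the pairs with $x=y$. Thus $\Lambda\oplus\Lambda^{-2}$ has a nowhere vanishing section, and
$$\Lambda\oplus\Lambda^{-2}\cong R_0\oplus\Lambda^{-1}.$$
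In terms of $\lambda=[\Lambda]\in K_0(R_0)$, this gives $(1-\lambda)(1-\lambda^{-2})=0$, or equivalently $(1-\lambda)^2(1+\lambda)=0$. Moreover, three general sections of $\Lambda$ have no common zero, and their Koszul complex shows that $(1-\lambda)^3=0$. Adding the last two relations, we obtain
$$2(1-\lambda)^2=0.$$

Two general sections of $\Lambda$ vanish together on a finite scheme $Z$ contained in the smooth locus of $\Spec R_0$. By the Koszul resolution, $\lambda^{-2}(1-\lambda)^2=[\cO_Z]$, and this class lies in $F^2K_0(R_0)$. It is killed by $2$, so it is zero by Theorem~\ref{roitman}. Hence $2\lambda=1+\lambda^2$, and Theorem~\ref{suslin} gives $\Lambda\oplus\Lambda\cong R_0\oplus\Lambda^2$. The two components of a nowhere vanishing section of $\Lambda\oplus\Lambda$ generate $\Lambda$.
\end{proof}

\section{The proofs of Theorem~\ref{EMB} and Corollary~\ref{COR}}\label{emb/sec}

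It remains to replace $s_1$ and $s_2$ by sections of the form $\Delta f$. The following lemma plays for pairs of points the role that Proposition~\ref{key}(b) played for tangent vectors.

\begin{lemma}\label{exchange}
Let $\sigma_1,\dots,\sigma_{2n-1},s\in M$ be sections of $L$ with no common zero. Let $\Sigma\subset\widetilde X$ be the common zero set of the $\sigma_i$, with its reduced structure. Suppose that $\Sigma\cap E$ is finite and that $p\colon\Sigma\to X$ is a closed embedding. Then $A=k[f,w_1,\dots,w_c]$ for some elements $f,w_i$ such that the section $\Delta(f+P(w))$ has no zero on $\Sigma$, for every polynomial $P$.
\end{lemma}

\begin{proof}
The set $\Sigma$ is $\tau$-invariant. Its components have dimension at least one, so $\Sigma-E$ is dense in $\Sigma$. Hence, two elements of $I$ that agree on $\Sigma$ as functions also agree as sections of $L|_\Sigma$.

Since $p^*\colon A\to\cO(\Sigma)$ is onto, there is $f\in A$ with $p^*f=s/2$ as functions on $\Sigma$. As $s$ is skew-symmetric, $\Delta f=s$ on $\Sigma$. Let $B$ be the subalgebra of all $b\in A$ such that $p^*b\in\cO(\Sigma)$ is $\tau$-invariant. Then $\Delta(f+b)=s$ on $\Sigma$ for all $b\in B$, and this section has no zero on $\Sigma$.

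It suffices to show that $A=B+Bf$. Let $a\in A$. The section $s$ generates $L|_\Sigma$, so $\Delta a=\varphi s$ on $\Sigma$ for some $\varphi\in\cO(\Sigma)$. On $\Sigma-E$, the function $\varphi$ is a quotient of two skew-symmetric functions. So it is $\tau$-invariant, and $\varphi=p^*b$ with $b\in B$. Then $\Delta(a-bf)=\Delta a-\varphi s=0$ on $\Sigma$, that is, $a-bf\in B$.
\end{proof}

To verify the hypothesis on $p$, we use the following description.

\begin{lemma}\label{fibers}
Let $g\colon X\to\A^r$ be a finite morphism with curvilinear fibers, and let $D\subset\widetilde X$ be the zero scheme of the sections $\Delta g_i$. Then $p\colon D\to X$ is finite. The second projection identifies its fiber $D_x$ with a subscheme of $Z=g^{-1}(g(x))$, whose length is one less than that of $Z$.
\end{lemma}

\begin{proof}
We have $D=\PP(I/(\Delta g))$. The restriction of the module $I/(\Delta g)$ to $\{x\}\times X$ is the ideal $\fm$ of $x$ in $\cO(Z)$. This ideal is principal, because $Z$ is curvilinear. So $D_x=\Spec(\cO(Z)/\Ann\fm)$, whose length is $\dim_k\fm$. Finally, $D$ is proper over $X\times_{\A^r}X$, which is finite over $X$. Being proper with finite fibers, $p|_D$ is finite.
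\end{proof}

\begin{proof}[Proof of Theorem~\ref{EMB}]
We recall the two known implications. Let $i\colon X\to\A^{2n}$ be a closed embedding with normal bundle $\nu$. Then $c(\nu)=s(X)$, and the self-intersection formula \cite[Corollary 6.3]{Fu98} gives $s_n(X)=c_n(\nu)=i^*[X]$. This is zero, because $\CH^n(\A^{2n})=0$. So (4) implies (1).

Assume (1). By the Forster--Swan theorem there is a surjection $A^{2n}\to\Omega$. Its kernel $K$ is projective of rank $n$, with $c_n(K)=(-1)^ns_n(X)=0$. By Theorem~\ref{murthy}, $K\cong K'\oplus A$. Then $\Omega\oplus K'$ is stably free of rank $2n-1$, hence free by Theorem~\ref{suslin}. This proves (2).

Since $2(2n-1)>3n$ for $n\geq3$, Theorem~\ref{IMM} shows that (2) implies (3).

\medskip
Now assume (3). Take $g$, $s_1$ and $s_2$ from Propositions~\ref{position} and~\ref{formal}, and let $D\subset\widetilde X$ be the zero scheme of the $\Delta g_i$. The fibers of $g$ are curvilinear, so Lemma~\ref{fibers} applies.

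Consider the pairs $(x,\eta)$, where $\eta$ is a subscheme of $D_x$ of length $2$. For such a pair, the fiber of $g$ through $x$ has length at least $3$, so $x$ lies in a member of $\cH_3(g)$. For each $x$ there are only finitely many $\eta$. Hence, these pairs form a set of dimension at most one.

Let $V\subset A$ be a finite dimensional subspace that contains $1$ and generates the algebra $A$. For $h\in V$, put
$$s=s_2+(h\otimes1+1\otimes h)\,s_1\in M.$$
The sections $\Delta g_i$, $s$, $s_1$ have no common zero. If $s$ vanishes on $\eta$, then $s_1$ generates $L|_\eta$, and the vanishing of $s$ on $\eta$ reads
$$h(x)+h|_\eta=-s_2/s_1\quad\text{in }\cO(\eta).$$
The left side is a surjective linear map $V\to\cO(\eta)$, since $\eta$ is a subscheme of $X$ and $2\neq0$. So each pair $(x,\eta)$ imposes two independent affine conditions on $h$, and for general $h$ the section $s$ vanishes on no $\eta$. In the same way, the vanishing of $s$ at a given point of $D$ is a non-trivial condition on $h$. The set $D\cap E=\cT(g)$ has dimension at most one, so for general $h$ the section $s$ has only finitely many zeros on it.

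Fix such an $h$. The zero scheme of $s$ on $D$ is finite over $X$, with fibers of length at most one. Hence $p$ restricts to a closed embedding on it, and on its reduction $\Sigma$. Moreover, $\Sigma\cap E$ is finite. We apply Lemma~\ref{exchange} to the sections $\Delta g_i$ and $s$, with $s_1$ as the last section, and we put $f_1=f+P(w)$ with $P$ general of degree at most $2$. Let $g'=(g,f_1)$. Then the sections $\Delta g'_i$ and $s$ have no common zero. By Lemma~\ref{general}(a), applied to $\cH_3(g)$ and to $\cT(g)$,
$$\cH_3(g')=\emptyset\qquad\text{and}\qquad\dim\cT(g')\leq0.$$

So $g'\colon X\to\A^{2n-1}$ is a finite morphism whose fibers have length at most $2$. By Lemma~\ref{fibers}, $p$ restricts to a closed embedding on the zero scheme of the $\Delta g'_i$, and this scheme meets $E$ in the finite set $\cT(g')$. We apply Lemma~\ref{exchange} again, to the sections $\Delta g'_i$ with $s$ as the last section. It gives $f_2\in A$ such that the $\Delta g'_i$ and $\Delta f_2$ have no common zero. The morphism $(g',f_2)\colon X\to\A^{2n}$ is finite and $\cH_2(g',f_2)=\emptyset$, so it is a closed embedding. This proves (4).
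\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR}]
In case (c) we have $s(X)=1$. In the other two cases we recall why $\CH_0(X)=0$. Over $\overline\F_p$, a smooth affine curve has torsion Picard group. So $\CH_0(X)$ is a torsion group, and it is zero by Theorem~\ref{roitman}. If $X$ is uniruled, every point of some dense open set $U$ lies on a rational curve that is closed in $X$. The normalization of such a curve is an open subset of $\A^1$, so the class of the point is zero. Since $\CH_0(X)$ is generated by the points of $U$, it vanishes. In all cases $s_n(X)=0$, and Theorem~\ref{EMB} applies.
\end{proof}

\section{Final remarks}\label{final/sec}

\begin{enumerate}
\item The dimension $2n$ in Corollary~\ref{COR}(b) is optimal over $\C$. Take a smooth affine variety $Y$ of dimension $n-1$ with $s_{n-1}(Y)\neq0$, as in \cite{BMS89}, and put $X=Y\times\A^1$. Then $X$ is uniruled and $s_{n-1}(X)\neq0$. For a closed embedding in $\A^{2n-1}$, this would be the top Chern class of the normal bundle, which is zero by the self-intersection formula.

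\item The Bloch--Beilinson conjectures predict that $\CH_0(X)=0$ for every smooth affine variety of dimension at least $2$ over $\overline\Q$. By Theorem~\ref{EMB}, they imply that every such variety of dimension $n\geq3$ embeds in $\A^{2n}$.

\item The hypothesis $n\geq3$ enters twice: in the inequality $2(2n-1)>3n$, and in the bound $\dim\cH_3(g)\leq1$, which lets us remove all the triple points of $g$ with one more function. For $n=2$ both steps fail, and our method gives no answer. For $n=1$ the equivalence of (1) and (3) is false, as $\A^1_\C-\{0\}$ has trivial tangent bundle and no finite \'etale morphism to $\A^1_\C$. We have also left out characteristic $2$, where neither the equality $\cC(df)=\cC(f)$ nor the splitting $A\otimes A=R\oplus M$ holds.
\end{enumerate}

\end{document}
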